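# PCA and approximate message passing are computationally optimal: sharp thresholds by reduction

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is conjectured that no polynomial-time test detects the spike of a spiked random matrix below the PCA threshold, and that no polynomial-time estimator has smaller error than approximate message passing (AMP). Until now these sharp predictions were supported only by lower bounds against restricted classes of algorithms. We derive both, against all polynomial-time algorithms, from an established hardness conjecture that contains no threshold: noisy single-index models of generative exponent at least three cannot be detected from linearly many samples. The detection result covers the spiked Wigner model and the spiked Wishart model with spikes of either sign, and for the Wishart model we prove a converse. The estimation result covers the spiked Wigner model with any i.i.d. prior of finite variance and any signal strength.

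## 1. Introduction

### 1.1 The two conjectures

Fix a law $\pi$ on $\mathbb R$ with second moment 1, and let $x\in\mathbb R^n$ have i.i.d. entries from $\pi$.

- In the **spiked Wigner model** we observe $Y=\frac{\lambda}{\sqrt n}xx^\top+W$. Here $W$ is a GOE matrix, with off-diagonal variance 1 and diagonal variance 2.
- In the **spiked Wishart model** we observe an $n\times N$ matrix, $N=\lceil\alpha n\rceil$, with i.i.d. columns $\mathcal N(0,I+\beta xx^\top/n)$, where $\beta>-1$.

*Strong detection* means distinguishing a model from its null with error probability $o(1)$. For centered $\pi$, PCA achieves it when $\lambda>1$, respectively $\alpha\beta^2>1$.

Perry, Wein, Bandeira and Moitra [PWBM] asked when PCA is optimal. They showed that it is statistically optimal for some priors, while for others exhaustive search beats it. This leaves the question of whether an *efficient* test can beat it. Lesieur, Krzakala and Zdeborová [LKZ] conjectured that none can. The Wishart version of this conjecture was formulated in [BKW].

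The second conjecture concerns estimation. For independent $x_1\sim\pi$ and $g\sim\mathcal N(0,1)$, put

$$\psi(\gamma)=\mathbb E\big[\mathbb E[x_1\mid \gamma x_1+\sqrt\gamma g]^2\big],\qquad \gamma_*=\inf\{\gamma>0:\lambda^2\psi(\gamma)<\gamma\},\qquad q_*=\psi(\gamma_*).$$

For subgaussian priors, Bayes AMP estimates $xx^\top$ with normalized mean squared error $1-q_*^2$ whenever its fixed point is stable, which holds for almost every $\lambda$ (see [MV, FJSW]). The Bayes error can be strictly smaller. The conjecture is that no efficient estimator improves on AMP [LKZ].

### 1.2 Best previous results

The statistical limits of the Wigner model are known [LM, EKJ]. Computational lower bounds are of two kinds.

*Restricted algorithms.* Low-degree polynomials fail below the PCA threshold [KWB, BKW, SW]. AMP is optimal among first-order methods [CMW, MWu]. It is also optimal among polynomials of constant degree [MWe], of degree $o(n^{1/60})$ [Li], and, by the recent theorem of Fu, Jones, Sohn and Wein, of degree $o(n)$ [FJSW]. Such bounds do not cover general algorithms, and general forms of the low-degree conjecture have counterexamples [BHJK].

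*Reductions.* Reductions from planted clique [BR, BBH], and between the two spiked models [BH], cover all efficient algorithms but do not track constants in the signal strength. For a fixed prior, the whole hard phase lies within a constant factor. Nagda and Wein [NW] reduce weak detection to the strong detection conjecture. They note that existing reduction-based hardness does not reach the threshold $\lambda=1$. I know of no earlier reduction that yields either this threshold or the AMP error.

### 1.3 New results

For $\sigma\in(0,1)$ write $\bar\sigma=\sqrt{1-\sigma^2}$.

A *noisy single-index model* has a hidden uniform unit vector $s\in\mathbb R^d$. A sample is $(a,y)$, where $a\sim\mathcal N(0,I_d)$ and the label $y$ is a fixed randomized function of $\bar\sigma\langle a,s\rangle+\sigma g$, with $g\sim\mathcal N(0,1)$ independent. Under the null, $y$ has the same law but is independent of $a$. The model has *generative exponent at least three* if $\mathbb E[\langle a,s\rangle\mid y]=0$ and $\mathbb E[\langle a,s\rangle^2\mid y]=1$.

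> **Hypothesis SI.** For every noisy single-index model of generative exponent at least three and every constant $C$, no efficient test with $Cd$ samples has both error probabilities at most $1/3$ for infinitely many $d$.

Much more is believed. Damian, Pillaud-Vivien, Lee and Bruna [DPLB] proved that statistical query and low-degree algorithms need about $d^{3/2}$ samples or more. So SI has polynomial slack. The constant noise $\sigma$ excludes lattice methods such as those of [ZSWB].

**Theorem 1.** *Assume SI.*

*(a) Let $\pi$ be bounded and centered. No efficient test achieves strong detection in the spiked Wigner model with $\lambda<1$, or in the spiked Wishart model with $\alpha\beta^2<1$.*

*(b) For every $\pi$ and every $\lambda>0$, every efficient estimator $\hat M$ in the spiked Wigner model satisfies*

$$\liminf_{n\to\infty}n^{-2}\,\mathbb E\|\hat M(Y)-xx^\top\|_F^2\ \ge\ 1-q_*^2 .$$

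Theorem 1 follows from two unconditional reductions. Their source problem is non-Gaussian component analysis (NGCA). Call a law $\nu$ of $(y,w)\in\mathbb R^2$ *standard* if $\mathbb E[w\mid y]=0$ and $\mathbb E[w^2\mid y]=1$. In $\mathrm{NGCA}(\nu,\sigma)$ with $n$ samples, the pairs $(y_i,w_i)$ are i.i.d. from $\nu$. We observe the labels $y_i$ and the $n\times d$ matrix

$$A=(\bar\sigma w+\sigma z)s^\top+G(I-ss^\top),\tag{1}$$

where $s$ is a uniform unit vector and $z,G$ have i.i.d. standard Gaussian entries. Under the null, $A=G$.

We write $\mathrm{NGCA}(\pi,\sigma)$ when the label is constant and $w_i\sim\pi$. This is the "parallel pancakes" problem [DKS], or the problem of a noisy vector planted in a random subspace [MaW].

**Theorem 2 (detection).** *Let $\pi$ be centered with finite fourth moment. Consider the statements that efficient strong detection is possible:*

- *(W) in the spiked Wigner model, for some $\lambda<1$;*
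- *(C) in the spiked Wishart model, for some $\alpha,\beta$ with $\alpha\beta^2<1$;*
- *(N) in $\mathrm{NGCA}(\pi,\sigma)$ with $d=\lfloor\varepsilon n\rfloor$, for some $\sigma\in(0,1)$ and $\varepsilon>0$.*

*Then (W) $\Rightarrow$ (N) $\Leftrightarrow$ (C). In the first implication one may take $\sigma=1/2$.*

Thus, prior by prior, the sharp Wishart conjecture is *equivalent* to a coarse sample-complexity statement, and it implies the Wigner conjecture.

**Theorem 3 (estimation).** *Let $\lambda,\delta>0$. Suppose that in the spiked Wigner model an efficient algorithm outputs $M(Y)$ with $\|M\|_F\le1$, and that*

$$\mathbb P\big(\langle M,xx^\top\rangle\ge(q_*+\delta)n\big)\ge\delta$$

*for infinitely many $n$. Then there are a standard $\nu$ with $w$ bounded, constants $\sigma,C,c>0$, and an efficient algorithm using $Cd$ samples of $\mathrm{NGCA}(\nu,\sigma)$ that does the following for infinitely many $d$. It tests against the null with errors at most $0.1$, and with probability at least $0.9$ it finds a unit vector $\hat s$ with $|\langle\hat s,s\rangle|\ge c$.*

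The reductions have polynomial overhead and $d=\Theta(n)$, so they also transfer quasi-polynomial and subexponential hardness. In particular, by [NW, main theorem], if SI holds against quasi-polynomial time, then linear spectral statistics have the optimal efficient ROC curve for $\lambda<1$ and finitely supported centered priors. (Their normalization of the spike changes $Y$ by a stochastically bounded amount in Frobenius norm, which our proof tolerates.)

### 1.4 Ideas

Below the PCA threshold, a spiked model with a suitable rotation-invariant prior has an essentially Gaussian posterior with bounded covariance. We sample such a matrix ourselves. We then build a matrix $A'$ with the same Gram matrix as the NGCA input $A$, such that $\bar\sigma A's$ plus noise is almost a posterior sample *whatever $s$ is*. The rotation taking $A'$ to $A$ carries our spike onto the hidden vector. Rotating a known spectrum onto a planted subspace goes back to the quiet planting of [BKW]. Our construction reproduces the actual spiked model, up to bounded Frobenius error.

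For estimation, we simulate $O(\log n)$ matrix–vector products from a scalar Gaussian channel. This draws on Bolthausen's conditioning [Bol], the orthogonalized AMP of [MWu], and the observation process of stochastic localization. The remainder of the matrix is spiked by the residual $x-\mathbb E[x\mid\text{channel}]$. Stability of the AMP fixed point says exactly that this residual model is below its own spectral threshold, so the first construction can generate it.

## 2. Preliminaries

"Efficient" means randomized polynomial time in the real-number model customary for average-case reductions. We allow exact linear algebra, sampling of Brownian bridges, and sampling and integration for fixed one-dimensional laws and their posteriors.

We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the operator norm. A vector or matrix is $O_P(b_n)$ if its Euclidean or Frobenius norm divided by $b_n$ is tight. "W.h.p." means with probability $1-o(1)$.

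Besides textbook facts, we use the following result. It combines the spherical-prior theorems of [PWBM] with their comparison of priors.

**Fact [PWBM].** *Let $x$ be rotation invariant with $|x|^2/n\to1$ in probability. Then the spiked Wigner law with $\lambda<1$, and the spiked Wishart law with $\alpha\beta^2<1$, are contiguous to their nulls. That is, events of null probability $o(1)$ have spiked probability $o(1)$.*

**Lemma 4.** *If $\nu$ is standard and $w$ is bounded, then SI implies that no efficient test for $\mathrm{NGCA}(\nu,\sigma)$ with $O(d)$ samples has errors at most $0.1$ for infinitely many $d$.*

*Proof.* Choose $\sigma_1$ with $\bar\sigma_1^2=\bar\sigma$, and let $t=\bar\sigma_1w+\sigma_1g_1$ with $g_1$ standard Gaussian. The conditional density $f(t\mid y)$ is a mixture of Gaussians with bounded means and variance $\sigma_1^2<1$. Hence $pf(t\mid y)\le\phi(t)$ for some $p\in(0,1)$, where $\phi$ is the standard normal density.

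With probability $p$ draw $(y,t)$ as above. Otherwise put $y=*$ and draw $t$ from the density $(\phi-p\,\mathbb Ef(\cdot\mid y))/(1-p)$. Then $t\sim\mathcal N(0,1)$. Given any label, $t$ has mean 0 and variance 1; for the label $*$ this follows by subtraction.

Put $\langle a,s\rangle=\bar\sigma_1t+\sigma_1g_2$ with $g_2$ a fresh standard Gaussian, and let $a$ be standard Gaussian on $s^\perp$. Then $a\sim\mathcal N(0,I)$ and $t=\bar\sigma_1\langle a,s\rangle+\sigma_1g$ with $g$ independent of $a$. So this is a noisy single-index model of generative exponent at least three. Its samples with $y\neq*$ are samples of $\mathrm{NGCA}(\nu,\sigma)$, under both hypotheses. ∎

**Proof of Theorem 1 from Theorems 2 and 3.** Part (a) is Theorem 2 with Lemma 4. For (b), let $M=\hat M/\|\hat M\|_F$. Theorem 3 and Lemma 4 give $\langle M,xx^\top\rangle\le(q_*+o_P(1))n$. Now use $\|\hat M-xx^\top\|_F^2\ge|x|^4-\langle M,xx^\top\rangle_+^2$. ∎

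The next lemma lets fresh noise absorb an arbitrary small error.

**Lemma 5.** *Let $\xi$ be a GOE or i.i.d. standard Gaussian matrix, $E$ a fixed matrix of the same type, $b>0$, and $f$ a function with values in $[0,1]$. Then*

$$\mathbb Ef(b\xi+E)\ \ge\ (\mathbb Ef(b\xi))^2\exp(-\|E\|_F^2/b^2).$$

*Proof.* The likelihood ratio between the two Gaussian laws has second moment at most $\exp(\|E\|_F^2/b^2)$. Apply Cauchy–Schwarz. ∎

## 3. The transfer theorem

Split the coordinates into a fixed number $K$ of blocks, of sizes $n_k$ with $n_k/n\to p_k>0$. A subscript $k$ denotes the rows in block $k$. Let $\mathcal O=O(n_1)\times\dots\times O(n_K)$. A vector $w$ is *balanced* if $|w_k|=\sqrt{n_k}+O_P(1)$ for each $k$.

We use three *channels* $\Phi(w,W)$, with signal $w$ and noise $W$.

- **Wigner:** $\Phi=\frac\lambda{\sqrt n}D^{1/2}ww^\top D^{1/2}+W$, where $W$ is GOE and $D=\mathrm{diag}(c_kI_{n_k})$ for constants $c_k>0$.
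- **Wishart** ($K=1$): $\Phi=(I+\beta ww^\top/n)^{1/2}W$, where $W$ is $n\times N$ standard Gaussian.
- **NGCA** ($K=1$): $\Phi$ is the right side of (1), with $W=(z,G,s)$.

The group $\mathcal O$ acts on outputs and on noise, by conjugation in the first case and by left multiplication (fixing $s$) in the others. We denote the action by $O\cdot Y$. The noise law is invariant, and $\Phi(Ow,O\cdot W)=O\cdot\Phi(w,W)$.

Each channel is also stable. Suppose $w$ is balanced, $w'=w+O_P(1)$, and $Q\in\mathcal O$ satisfies $Q=I+O_P(n^{-1/2})$. Then, whatever the dependence among these variables,

$$\Phi(w',Q\cdot W)=\Phi(w,W)+O_P(1).\tag{2}$$

This holds because the noise has operator norm $O_P(\sqrt n)$ and $ww^\top-w'w'^\top=O_P(\sqrt n)$. In the Wishart case, write $\Phi=W+f(|w|^2/n)\,ww^\top W/n$, where $f(t)=(\sqrt{1+\beta t}-1)/t$ is smooth near 1.

**Definition.** A *surrogate* for $\Phi$, with bounds $0<\kappa\le1\le\kappa'$, consists of:

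- a balanced $\tilde w$ and independent noise $W^\circ$, such that $Y^\circ=\Phi(\tilde w,W^\circ)$ can be sampled efficiently up to $o(1)$ in total variation;
- an efficiently computable $\Sigma=\Sigma(Y^\circ)$ with $\kappa I\preceq\Sigma\preceq\kappa'I$;
- a vector $w^\circ=\tilde w+O_P(1)$ whose conditional law given $Y^\circ$ is $\mathcal N(0,\Sigma)$.

We treat the sampling as exact, since events of probability $o(1)$ affect nothing below.

**Definition.** A *$\sigma$-anchor* is a random tuple $(x,A,s,g)$, with $A\in\mathbb R^{n\times d}$ and $s$ a unit vector, such that:

1. its law is invariant under $(x,A,s,g)\mapsto(Ox,OA,s,Og)$ for $O\in\mathcal O$, the norms $|x_k|$ are deterministic, and $x$ is balanced;
2. $g\sim\mathcal N(0,I_n)$ is independent of $(A,s)$, and $x=\bar\sigma As+\sigma g+O_P(1)$;
3. $As$ is balanced, and w.h.p. each $A_k$ has smallest singular value at least $\sqrt{n_k}-2\sqrt d$.

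**Theorem 6 (transfer).** *Let $\Phi$ have a surrogate with bounds $\kappa,\kappa'$, and let $\sigma^2<\kappa$. Let $d=\lfloor\varepsilon n\rfloor$, with $\varepsilon>0$ small enough in terms of $\kappa,\kappa',\sigma$ and the $p_k$. There is an efficient randomized map $\mathcal R$ on $n\times d$ matrices with the following properties.*

*(i) For $Q\in\mathcal O$, $\mathcal R(QA)$ has the law of $Q\cdot\mathcal R(A)$.*

*(ii) If the law of $A$ is $\mathcal O$-invariant, then $\mathcal R(A)$ has the law of $O\cdot Y^\circ$, with $O$ Haar in $\mathcal O$ and independent of $Y^\circ$.*

*(iii) For a $\sigma$-anchor, $\mathcal R(A)=\Phi(x,W)+O_P(1)$ for some noise $W$ independent of $x$.*

*Proof.* Put $\vartheta=(\kappa-\sigma^2)/2$. The map is as follows.

1. Draw $Y^\circ$ and set $\Sigma_1=(\Sigma-\sigma^2I)/\bar\sigma^2-\vartheta I\succ0$.
2. Draw standard Gaussian $n\times d$ matrices $Z,Z'$ and set $F=\Sigma_1^{1/2}Z'$. Let $P_k$ project $\mathbb R^{n_k}$ onto the column space of $F_k$. Put $H_k=F_k+\sqrt\vartheta P_kZ_k$.
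3. Draw uniform isometries $J_k:\mathbb R^d\to\ker P_k$ and set
$$A'_k=H_k+J_k\,(A_k^\top A_k-H_k^\top H_k)^{1/2}.$$
If the matrix under the root is not positive semidefinite, use the fallback $A'_k=J_k(A_k^\top A_k)^{1/2}$.
4. In either case $A_k'^\top A_k'=A_k^\top A_k$. Draw $O$ uniformly from $\{O\in\mathcal O:OA'=A\}$ and output $O\cdot Y^\circ$.

Steps 1–3 see $A$ only through the Gram matrices of its blocks. So replacing $A$ by $QA$ replaces $O$ by $QO$ and changes nothing else. This gives (i) and (ii). We turn to (iii).

*The fallback is not used.* Given $Y^\circ$, the variable $|w_k^\circ|^2$ has mean $\operatorname{tr}\Sigma_{kk}$ and variance $O(n)$. Since $w^\circ$ is balanced, $\operatorname{tr}\Sigma_{kk}=n_k+O_P(\sqrt n)$. Therefore

$$\operatorname{tr}(\Sigma_1)_{kk}=(1-\vartheta)n_k+O_P(\sqrt n).\tag{3}$$

Chevet's inequality gives $\mathbb E\|BZ'\|\le\|B\|_F+\|B\|\sqrt d$ for fixed $B$. Also $\|P_kZ_k\|\le3\sqrt d$ w.h.p. With Gaussian concentration, these give, w.h.p.,

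$$\|H_k\|\le\sqrt{(1-\vartheta)n_k}+C(\kappa',\sigma)\sqrt d.$$

For small $\varepsilon$ this is less than $\sqrt{n_k}-2\sqrt d$. So w.h.p. the fallback is not used.

*The rotated hidden vector is a posterior sample.* Outside the fallback,

$$A'_ks=F_ks+\sqrt\vartheta P_kZ_ks+\ell_ke_k,\qquad \ell_k^2=|A_ks|^2-|H_ks|^2.$$

Given $(A,s,Y^\circ,Z,Z')$, the $e_k$ are independent uniform unit vectors in $\ker P_k$. (In the fallback case, draw them so.) By (3) and Chebyshev's inequality,

$$|H_ks|^2=(1-\vartheta)n_k+\vartheta d+O_P(\sqrt n).$$

Hence $\ell_k=\sqrt{\vartheta(n_k-d)}+O_P(1)$.

Let $\chi_k$ be fresh chi variables with $n_k-d$ degrees of freedom, and set $\zeta_k=P_kZ_ks+\chi_ke_k$. Given $(A,s,Y^\circ,Z')$, the vector $\zeta$ is standard Gaussian, and

$$A's=Fs+\sqrt\vartheta\,\zeta+O_P(1).$$

The vector $g$ is independent of $(A,s)$ and of all the fresh randomness. So $O^\top g$ is standard Gaussian and independent of them too. Define

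$$w^\circ=\bar\sigma(Fs+\sqrt\vartheta\,\zeta)+\sigma O^\top g.$$

Given $Y^\circ$, this is exactly a centered Gaussian with covariance $\bar\sigma^2(\Sigma_1+\vartheta I)+\sigma^2I=\Sigma$. Using fresh randomness, draw $(\tilde w,W^\circ)$ from its conditional law given $(Y^\circ,w^\circ)$ under the surrogate. Then

$$O^\top x=\bar\sigma A's+\sigma O^\top g+O_P(1)=w^\circ+O_P(1)=\tilde w+O_P(1).$$

*Identifying the noise.* Let $\Omega=(\tilde w,W^\circ,O^\top x)$. Multiplying $x,A,g,O$ on the left by a fixed element of $\mathcal O$ preserves the joint law of all the variables and leaves $\Omega$ unchanged. Thus $O$ is Haar and independent of $\Omega$.

Let $Q\in\mathcal O$ rotate each $\tilde w_k$ to the direction of $(O^\top x)_k$, within the plane they span. Then $Q$ is a function of $\Omega$ and $Q=I+O_P(n^{-1/2})$. The matrix $O'=OQ$ is again Haar and independent of $\Omega$. Moreover

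$$x_k=|x_k|\,O'_k\tilde w_k/|\tilde w_k|,$$

so $x$ is a function of $(O',\tilde w)$.

Put $W=O'\cdot W^\circ$. Given $(O',\tilde w)$ it has the noise law, so it is independent of $x$. Finally, by (2),

$$\Phi(x,W)=O\cdot\Phi(O^\top x,\,Q\cdot W^\circ)=O\cdot\Phi(\tilde w,W^\circ)+O_P(1).\qquad∎$$

**Corollary 7.** *In the setting of Theorem 6, let $A$ be given by (1), where $w$ is any balanced random vector independent of $(z,G,s)$. Then $\mathcal R(A)=\Phi(w,W)+O_P(1)$ for some noise $W$ independent of $w$.*

*Proof.* First replace $w$ by a vector $x$ that is uniform on the $\mathcal O$-orbit of a deterministic balanced vector. Let $u=As=\bar\sigma x+\sigma z$, which is balanced. Write $x_k=t_ku_k+\ell_ke_k$, where $e_k\perp u_k$ is a unit vector. Then

$$t_k=\bar\sigma+O_P(n^{-1/2}),\qquad \ell_k=\sigma\sqrt{n_k}+O_P(1).$$

By invariance, given $(A,s)$ the $e_k$ are independent and uniform in $u_k^\perp$. Put $g_k=\chi_ke_k+h_ku_k/|u_k|$, with fresh $\chi_k\sim\chi(n_k-1)$ and $h_k\sim\mathcal N(0,1)$. This gives conditions 1 and 2 of an anchor.

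Resampling the lengths $|u_k|$ from $\chi(n_k)$ changes $A$ by $O_P(1)$ and makes it standard Gaussian. This gives condition 3. So Theorem 6(iii) applies.

For deterministic $w$, take $x$ uniform on its orbit and choose $Q(x)\in\mathcal O$ with $Q(x)x=w$. Apply $Q(x)$ to the input, the output and the noise, and use Theorem 6(i).

The conclusion now holds along every deterministic balanced sequence. It is therefore uniform over $\max_k\big||w_k|-\sqrt{n_k}\big|\le L$ for each fixed $L$. Conditioning on $w$ finishes the proof. ∎

## 4. Surrogates exist up to the threshold

**Lemma 8.** *Suppose that w.h.p. the law of $x$ given $Y$ is $\mathcal N(0,H^{-1})$ conditioned on a ball of radius $\varrho_n$, with $H=H(Y)\succeq hI$. Suppose also that $|x|\le\varrho_n-c\sqrt n$ w.h.p. Here $h,c>0$ are constants. Then the conditioning changes this law by $o_P(1)$ in total variation.*

*Proof.* Let $\mu=\mathcal N(0,H^{-1})$, and let $B_1\subset B_2$ be the two balls. W.h.p. $\mu(B_2)\le2\mu(B_1)$. Write $\mu(B_1)=F(t)$, where $F$ is the standard normal distribution function. Gaussian isoperimetry gives $\mu(B_2)\ge F(t+L)$ with $L=c\sqrt{hn}$.

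By log-concavity, $F(t+L)/F(t)$ decreases in $t$. At $t=-1$ it exceeds 2 for large $n$. So $t>-1$, and $\mu(B_2)\ge F(L-1)\to1$. ∎

To construct a surrogate it is enough that the bounds on $\Sigma$ hold w.h.p. and that the posterior is Gaussian up to $o_P(1)$ in total variation. One resets $\Sigma=I$ on the bad event and takes a maximal coupling.

**Proposition 9.** *The Wigner channel has a surrogate if $\lambda^2\sum_kp_kc_k^2<1$. Its bounds depend only on $\lambda$ and the $p_k,c_k$. For $D=I$ one may take $\kappa>1/4$.*

*Proof.* Write $x=D^{1/2}\tilde w$, $\bar c=\operatorname{tr}D/n$ and $S=|x|^2-n\bar c$. Give $x$ the law $\mathcal N(0,D)$ reweighted by

$$\exp(\lambda^2S^2/4n)\,\mathbf 1\{S\le\eta n\},$$

for a small constant $\eta>0$.

*The prior.* Under $\mathcal N(0,D)$, the standard chi-square bounds are

$$\mathbb P(S\le-t)\le e^{-t^2/(4\operatorname{tr}D^2)},\qquad \mathbb P(S\ge t)\le e^{-t^2/(4\operatorname{tr}D^2+4\|D\|t)}.$$

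We have $\lim\lambda^2\operatorname{tr}D^2/n<1$. So for small $\eta$ the weight has a bounded moment of some order greater than 1. Its mean is at least $1-o(1)$. By Hölder's inequality, $O_P$ and w.h.p. statements carry over from $\mathcal N(0,D)$. In particular $\tilde w$ is balanced. Rejection sampling with the weight truncated at $n$ samples it efficiently.

*The posterior.* The likelihood of $Y^\circ$ relative to the GOE is

$$\exp\Big(\frac{\lambda\, x^\top Y^\circ x}{2\sqrt n}-\frac{\lambda^2|x|^4}{4n}\Big).$$

The weight cancels the quartic term. So the posterior density is proportional to $e^{-x^\top Hx/2}\mathbf 1\{S\le\eta n\}$, where

$$H=D^{-1}+\lambda^2\bar cI-\frac{\lambda Y^\circ}{\sqrt n}=\lambda^2\bar cI+B-\frac{\lambda W^\circ}{\sqrt n},\qquad B=D^{-1}-\frac{\lambda^2xx^\top}{n}.$$

*The spectrum of $H$.* Fix $0<\theta<1/\max_kc_k$ so small that

$$\Lambda:=\lambda^2\sum_k\frac{p_kc_k^2}{1-\theta c_k}<1.$$

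Then $\lambda^2x^\top(D^{-1}-\theta I)^{-1}x/n\to\Lambda$ in probability. By the Sherman–Morrison formula, w.h.p. $B\succ\theta I$ and

$$\frac{\lambda^2}n\operatorname{tr}(B-\theta I)^{-1}=\lambda^2\sum_k\frac{p_kc_k}{1-\theta c_k}+o(1)=\lambda^2\bar c+\theta\Lambda+o(1).$$

On the unit sphere, the increments of $v\mapsto v^\top W^\circ v$ have variance $4(1-\langle v,v'\rangle^2)\le4|v-v'|^2$. Condition on $x$ and let $g\sim\mathcal N(0,I)$. The Sudakov–Fernique inequality gives

$$\mathbb E\,\lambda_{\max}\Big(\frac{\lambda W^\circ}{\sqrt n}-B\Big)\le\mathbb E\max_{|v|=1}\Big(\frac{2\lambda\langle g,v\rangle}{\sqrt n}-v^\top Bv\Big)\le-\theta+\frac{\lambda^2}n\operatorname{tr}(B-\theta I)^{-1}.$$

By Gaussian concentration, $H\succeq\frac12\theta(1-\Lambda)I$ w.h.p. In the other direction,

$$H\preceq D^{-1}+(\lambda^2\bar c+2\lambda+o_P(1))I.$$

For $D=I$ this bound is $(1+\lambda)^2+o_P(1)$, and $(1+\lambda)^2<4$. Apply Lemma 8 and take $\Sigma=D^{-1/2}H^{-1}D^{-1/2}$. ∎

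**Proposition 10.** *The Wishart channel has a surrogate if $\alpha\beta^2<1$.*

*Proof.* Put $\theta=\beta/(1+\beta)<1$ and $\alpha_n=N/(n-2)$. The function $|\theta t/(1-\theta t)|$ increases in $t$ while $\theta t<1$, and equals $|\beta|$ at $t=1$. So we can choose $\eta>0$ such that, on $(0,1+\eta]$, we have $\theta t<1$ and $\alpha(\theta t/(1-\theta t))^2$ is bounded by a constant less than 1.

Write $t=|w|^2/n$ and $b_n=(1-2/n)(1+\alpha_n\beta)$. Draw $w$ with density proportional to

$$e^{-b_n|w|^2/2}(1-\theta t)^{-N/2}\,\mathbf 1\{t\le1+\eta\}.$$

Its direction is uniform. The density of $t$ is proportional to $e^{(n-2)\varphi(t)/2}$, where

$$\varphi(t)=\log t-(1+\alpha_n\beta)t-\alpha_n\log(1-\theta t).$$

We have $\varphi'(1)=0$ and

$$\varphi''(t)=-t^{-2}\Big[1-\alpha_n\Big(\frac{\theta t}{1-\theta t}\Big)^2\Big]\le-c<0.$$

So $t=1+O_P(n^{-1/2})$, and $t$ is easy to sample.

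Set $\tilde w=w\sqrt{(1-\theta)/(1-\theta t)}$, so that $\tilde w=w+O_P(1)$. Then

$$(I+\beta\tilde w\tilde w^\top/n)^{-1}=I-\theta ww^\top/n.$$

The likelihood of $Y^\circ$ is therefore $(1-\theta t)^{N/2}\exp(\theta|Y^{\circ\top}w|^2/2n)$. The posterior density of $w$ is proportional to $e^{-w^\top Hw/2}\mathbf 1\{t\le1+\eta\}$, where

$$H=b_nI-\theta\,Y^\circ Y^{\circ\top}/n.$$

Under the null, the spectrum of $Y^\circ Y^{\circ\top}/n$ lies w.h.p. within $o(1)$ of $[(\sqrt\alpha-1)_+^2,(\sqrt\alpha+1)^2]$. By the Fact, the same holds here. Hence $\|H\|$ is bounded w.h.p., and up to $o_P(1)$,

$$\lambda_{\min}(H)\ge\begin{cases}1+\alpha\beta&\text{if }\beta\le0\text{ and }\alpha\le1,\\ (1-|\beta|\sqrt\alpha)^2/(1+\beta)&\text{otherwise.}\end{cases}$$

Both values are positive. Apply Lemma 8 and take $\Sigma=H^{-1}$. ∎

**Proposition 11.** *The NGCA channel with noise level $\sigma_1$ and $d_1=\lfloor\varepsilon_1n\rfloor$ columns has a surrogate with $\kappa=\sigma_1^2$.*

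*Proof.* Let $Y^\circ\in\mathbb R^{n\times d_1}$, $h\in\mathbb R^{d_1}$ and $g\in\mathbb R^n$ be independent standard Gaussians. Put $s=h/|h|$ and

$$\tilde w=\bar\sigma_1Y^\circ s+\sigma_1g,\qquad w^\circ=\bar\sigma_1Y^\circ h/\sqrt{d_1}+\sigma_1g.$$

Then $w^\circ=\tilde w+O_P(1)$. Given $Y^\circ$, the vector $w^\circ$ is Gaussian with covariance $\bar\sigma_1^2Y^\circ Y^{\circ\top}/d_1+\sigma_1^2I$, which is bounded w.h.p.

Let $z=\sigma_1Y^\circ s-\bar\sigma_1g$. Given $s$, the vectors $\tilde w$ and $z$ are independent standard Gaussians, independent of $Y^\circ(I-ss^\top)$. Since $Y^\circ s=\bar\sigma_1\tilde w+\sigma_1z$, the matrix $Y^\circ$ has the form (1) with signal $\tilde w$. ∎

## 5. Detection: proof of Theorem 2

Since $\pi$ has a finite fourth moment, a vector with i.i.d. entries from $\pi$ is balanced (with $K=1$).

**(W) ⇒ (N).** Suppose a test strongly detects at some $\lambda<1$. Choose $\lambda_1\in(\lambda,1)$, and put $\rho=\lambda/\lambda_1$ and $\sigma=1/2$. Let $\mathcal R$ be the transfer map for the Wigner channel with strength $\lambda_1$ and $D=I$. Given an NGCA instance $A$, run the test on

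$$\rho\,\mathcal R(A)+\sqrt{1-\rho^2}\,\xi,$$

where $\xi$ is a fresh GOE matrix.

Under the null, Theorem 6(ii) shows that this matrix is spiked with strength $\lambda$ by a balanced rotation-invariant vector. By the Fact, the test answers "null" w.h.p.

Under the alternative, Corollary 7 gives $\mathcal R(A)=Y_1+E$. Here $Y_1$ has the spiked Wigner law with prior $\pi$ and strength $\lambda_1$, and $E=O_P(1)$. Let $p$ be the conditional probability, given $(Y_1,E)$, that the test errs. Let $p_0$ be the same probability with $E$ removed. Then $\mathbb Ep_0\to0$. Lemma 5 gives

$$p^2\le p_0\exp\big(\|E\|_F^2/(1-\rho^2)\big).$$

So $p\to0$ in probability, and $\mathbb Ep\to0$.

**(C) ⇒ (N).** Choose $\rho<1$ so that $\beta_1=\beta/\rho^2$ still satisfies $\beta_1>-1$ and $\alpha\beta_1^2<1$. With $\xi$ standard Gaussian, the map $X\mapsto\rho X+\sqrt{1-\rho^2}\,\xi$ takes spike strength $\beta_1$ to $\beta$. Repeat the previous argument, using Proposition 10 and any $\sigma$ with $\sigma^2<\kappa$.

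**(N) ⇒ (C).** Suppose a test strongly detects $\mathrm{NGCA}(\pi,\sigma_2)$ in dimension $\lfloor\varepsilon_1n\rfloor$. Choose $0<\sigma<\sigma_1<\sigma_2$. Let $\mathcal R$ and $\varepsilon$ be given by Theorem 6 for the channel of Proposition 11. Set $\alpha=1-\varepsilon$, so that $N=n-d$. Choose $\beta\in(-1,0)$ with

$$\mu:=\frac{\varepsilon}{\varepsilon+(1-\varepsilon)(1+\beta)}=\bar\sigma^2+\sigma^2\varepsilon.$$

This is possible because the fraction ranges over $(\varepsilon,1)$. Clearly $\alpha\beta^2<1$.

Given Wishart data $X$, let $V$ be the orthogonal complement of its columns. Let $A=\sqrt n\,U$, where $U$ is a uniform orthonormal basis of $V$. Under the null, $\mathcal R(A)$ is standard Gaussian by Theorem 6(ii).

Under the alternative, first let $x$ be uniform on a sphere of radius $\sqrt n+O(1)$. We have $V=(I+\beta xx^\top/n)^{-1/2}V_0$, where $V_0$ is a uniform $d$-dimensional subspace independent of $x$. Let $\mu_n$ and $\mu_0$ be the fractions of $|x|^2$ lying in $V$ and in $V_0$. The linear map fixes $x^\perp$ and scales $x$, so

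$$\frac{\mu_n}{1-\mu_n}=\frac{\mu_0}{(1-\mu_0)(1+\beta|x|^2/n)}.$$

Since $\mu_0=\varepsilon+O_P(n^{-1/2})$, we get $\mu_n=\mu+O_P(n^{-1/2})$. By invariance, $\mu_n$ is independent of $A$. Given both, the components of $x$ in $V$ and $V^\perp$ have independent uniform directions.

We can therefore generate $x$ from $A$ as follows. Draw a uniform unit vector $s$, a standard Gaussian $g$, and $\mu_n$, all independently. Rescale the two components of $\bar\sigma As+\sigma g$ to squared lengths $\mu_n|x|^2$ and $(1-\mu_n)|x|^2$.

Before rescaling, these squared lengths are $\bar\sigma^2n+\sigma^2d$ and $\sigma^2(n-d)$, up to $O_P(\sqrt n)$. By the choice of $\mu$, the rescaling moves the vector by $O_P(1)$. So $(x,A,s,g)$ is a $\sigma$-anchor.

Apply Theorem 6(iii), and pass to i.i.d. $x$ exactly as in Corollary 7. This shows that $\mathcal R(A)$ is an instance of $\mathrm{NGCA}(\pi,\sigma_1)$ plus $O_P(1)$. Mix in fresh noise with $\rho=\bar\sigma_2/\bar\sigma_1$, and conclude by Lemma 5 as before. ∎

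## 6. Estimation: proof of Theorem 3

We may assume that $\delta\le1$ and that $M$ is symmetric. We may also assume that $\pi$ is not a point mass, since otherwise $q_*=1$ and there is nothing to prove.

### 6.1 A scalar observation process

Let $x\sim\pi$ be a scalar, and let $y(\gamma)=\gamma x+B(\gamma)$ with $B$ an independent Brownian motion. Fix a large $R\ge1$. Put $\tau=0$ if $|x|>R$. Otherwise let $\tau$ be the first time that $|y|=R$.

Let $\mathcal F_\gamma$ record the path up to time $\gamma$, whether $\tau\le\gamma$, and the value of $x$ if so. Revealing $x$ in this way keeps the standardized residual bounded.

Let $\pi_R$ be $\pi$ conditioned on $[-R,R]$. Let $m(\gamma,y)$ and $v(\gamma,y)>0$ be the posterior mean and variance under $\pi_R$, given $y(\gamma)=y$. The conditional mean $\hat x(\gamma)$ and variance $V(\gamma)$ of $x$ given $\mathcal F_\gamma$ are

$$(\hat x(\gamma),V(\gamma))=\begin{cases}\big(m(\gamma,y(\gamma)),\,v(\gamma,y(\gamma))\big)&\text{if }\gamma<\tau,\\ (x,\,0)&\text{if }\gamma\ge\tau.\end{cases}$$

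In particular $V\le R^2$.

Put $\psi_R(\gamma)=\mathbb E\hat x(\gamma)^2$. Under $\pi_R$, the martingale $m(\gamma,y(\gamma))$ has quadratic variation $\int v^2$, because $\partial_ym=v$. Optional stopping gives

$$\psi_R(\gamma)=\psi_R(0)+\int_0^\gamma\mathbb EV(u)^2\,du+\mathbb E\big[v(\tau,y(\tau));\ 0<\tau\le\gamma\big].$$

The exit time through either barrier has a continuous density, by Girsanov's theorem. So $\psi_R$ is $C^1$ and

$$\psi_R'(\gamma)\ge\mathbb EV(\gamma)^2>0.\tag{4}$$

As $R\to\infty$, $\hat x(\gamma)$ converges almost surely to $\mathbb E[x\mid y(\gamma)]$. Fatou's lemma, applied to $1-\psi_R=\mathbb E(x-\hat x)^2$, gives $\limsup_R\psi_R(\gamma)\le\psi(\gamma)$.

### 6.2 Choice of constants

By the definition of $\gamma_*$ and the continuity of $\psi$, some $\gamma'>0$ satisfies $\lambda^2\psi(\gamma')<\gamma'$ and $\psi(\gamma')<q_*+\delta/2$. Fix $R$ and $\lambda<\lambda_1<\lambda_2$ such that

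$$\lambda_2^2\psi_R(\gamma')<\gamma',\qquad\psi_R(\gamma')<q_*+\delta/2.$$

Let $h(\gamma)=\gamma-\lambda_2^2\psi_R(\gamma)$, so that $h(0)\le0<h(\gamma')$. By Sard's theorem, $h$ has a regular value $\gamma_0\in(0,h(\gamma'))$. Let $\Gamma<\gamma'$ be the first point where $h=\gamma_0$. Then $h'(\Gamma)>0$, so by (4),

$$\lambda_2^2\,\mathbb EV(\Gamma)^2\le\lambda_2^2\psi_R'(\Gamma)<1,\qquad\psi_R(\Gamma)<q_*+\delta/2.\tag{5}$$

Define $\gamma_{t+1}=\gamma_0+\lambda_2^2\psi_R(\gamma_t)$ and $\Delta_t=\gamma_{t+1}-\gamma_t$. Then $\gamma_t$ increases strictly to $\Gamma$, and $\Delta_{t+1}/\Delta_t\to\lambda_2^2\psi_R'(\Gamma)\in(0,1)$. With the convention $\hat x(\gamma_{-1})=0$, the martingale property gives

$$\Delta_t=\lambda_2^2\,\mathbb E\big(\hat x(\gamma_t)-\hat x(\gamma_{t-1})\big)^2.\tag{6}$$

Let $T$ be the first $t$ with $n\Delta_t<\log n$. By geometric decay,

$$T=O(\log n),\qquad\sum_{t<T}\frac1{n\Delta_t}=o(1),\qquad n(\Gamma-\gamma_{T-1})=O(\log n).\tag{7}$$

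### 6.3 The NGCA instance and the hidden spike

Define $\nu$ as follows. Draw $x\sim\pi_R$ and let the label be $y=y(\Gamma)$. If $|y|<R$, put

$$w=\frac{x-m(\Gamma,y)}{\sqrt{v(\Gamma,y)}}.$$

Otherwise let $w$ be an independent uniform sign. This law is standard, and $w$ is bounded.

We are given $n$ samples $(y,A)$ of $\mathrm{NGCA}(\nu,\sigma)$ with $d=\lfloor\varepsilon n\rfloor$. The constants $\sigma$ and $\varepsilon$ are fixed in §6.4. Independently for each $i$, do the following.

- With probability $\pi(|x|>R)$, draw $x_i$ from $\pi$ conditioned on $|x|>R$, and draw its path $y_i(\cdot)$.
- Otherwise let $y_i(\cdot)$ be a Brownian bridge from $0$ to $y_i$ on $[0,\Gamma]$.
  - If the bridge leaves $(-R,R)$, draw $x_i$ from its posterior under $\pi_R$ given $y_i$.
  - If it does not, *define* $x_i=m(\Gamma,y_i)+\sqrt{v(\Gamma,y_i)}\,w_i$. This value is unknown to us.

Given $y(\Gamma)$, the path in §6.1 is a Brownian bridge independent of $x$. So the pairs $(x_i,y_i(\cdot))$ are i.i.d. copies of that process. In particular, $x$ has i.i.d. entries from $\pi$.

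Let $\mathcal D$ consist of the labels and everything we have just drawn. From $\mathcal D$ we can compute

$$m_t=(\hat x_i(\gamma_t))_i,\qquad m=(\hat x_i(\Gamma))_i,\qquad V_i=V_i(\Gamma).$$

The residual $r=x-m$ satisfies $r_i=\sqrt{V_i}\,w_i$ for every $i$. Given $\mathcal D$, the $w_i$ are independent, bounded, centered and of unit variance.

### 6.4 Generating the residual matrix

Round each $V_i$ up to $\bar V_i=\eta(\lfloor V_i/\eta\rfloor+1)$. By (5), we can choose $\eta$ with $\lambda_1^2\,\mathbb E\bar V_i^2<1$. Group the coordinates by the finitely many values of $\bar V_i$ that have positive probability, and let $D=\mathrm{diag}(\bar V_i)$. The block proportions converge in probability, and $w$ is balanced.

Proposition 9 gives a surrogate at strength $\lambda_1$. Fix $\sigma$ with $\sigma^2<\kappa$ and $\sigma\le\delta/(48R)$. Then fix $\varepsilon\le1/16$ small enough for Theorem 6. Corollary 7, applied conditionally on $\mathcal D$, produces

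$$Y'=\frac{\lambda_1}{\sqrt n}D^{1/2}ww^\top D^{1/2}+W''+O_P(1),$$

where $W''$ is GOE and independent of $(\mathcal D,w)$.

Put $\omega_i=(V_i/\bar V_i)^{1/2}\le1$. With a fresh GOE matrix $\xi$, set

$$Z_{ij}=\omega_i\omega_jY'_{ij}+(1-\omega_i^2\omega_j^2)^{1/2}\xi_{ij}.$$

Then

$$Z=\frac{\lambda_1}{\sqrt n}rr^\top+W'+O_P(1),\tag{8}$$

where $W'$ is GOE and independent of $(\mathcal D,w)$.

### 6.5 Generating the whole matrix

Apply Gram–Schmidt to $m_0,\dots,m_{T-1}$ to obtain orthonormal vectors $u_0,\dots,u_{T-1}$, using a fixed rule if a step degenerates. Let $P_t$ project onto the orthogonal complement of $u_0,\dots,u_{t-1}$. With $m_{-1}=0$, put

$$a_t=\langle x,u_t\rangle,\qquad b_t=\langle m_t,u_t\rangle=|P_tm_t|\le|m_t-m_{t-1}|.$$

We claim that w.h.p.

$$\lambda_1^2b_t^2\le n\Delta_t\quad\text{for all }t<T.\tag{9}$$

By (6), $|m_t-m_{t-1}|^2$ is a sum of i.i.d. terms with total mean $n\Delta_t/\lambda_2^2$. For $t=0$ use the law of large numbers. For $t\ge1$ the terms are at most $4R^2$, so Chebyshev's inequality bounds the failure probability by $C/(n\Delta_t)$. These bounds sum to $o(1)$ by (7).

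Set $\theta_t=\min(\lambda_1b_t/\sqrt n,\sqrt{\Delta_t})$. Draw fresh standard Gaussians $z_t\in\mathbb R^n$ and $h_t\in\mathbb R$, and compute

$$f_t=\frac{\theta_t}{\Delta_t}\big(y(\gamma_{t+1})-y(\gamma_t)\big)+\sqrt{1-\theta_t^2/\Delta_t}\;z_t.$$

Let $\mathcal G_t$ be generated by $x$, the paths up to time $\gamma_t$, and $(z_j,h_j)_{j<t}$. Then $u_0,\dots,u_t$ and $\theta_t$ are $\mathcal G_t$-measurable. Hence $f_t=\theta_tx+g_t$, where $g_t$ is standard Gaussian given $\mathcal G_t$.

Define $L_t(f)=u_t(P_{t+1}f)^\top+(P_{t+1}f)u_t^\top$ and compute

$$Y_1=\sum_{t<T}\Big[L_t(f_t)+\Big(\frac{\lambda_1b_t^2}{\sqrt n}+\sqrt2\,h_t\Big)u_tu_t^\top\Big]+P_TZP_T.$$

**Lemma 12.** *We have $Y_1=\frac{\lambda_1}{\sqrt n}xx^\top+W+E$, where $W$ is GOE and independent of $x$, and $\|E\|_F^2=O_P(\log n)$.*

*Proof.* Let

$$W^{(t)}=\sum_{t\le j<T}\big[L_j(g_j)+\sqrt2\,h_ju_ju_j^\top\big]+P_TW'P_T.$$

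We show by backward induction that, given $\mathcal G_t$, this is a GOE matrix on the range of $P_t$. For $t=T$ it follows from (8).

Suppose the claim holds for $t+1$. Since $P_{t+1}$ is $\mathcal G_t$-measurable, $W^{(t+1)}$ is independent of $(g_t,h_t)$ given $\mathcal G_t$. The term $j=t$ then supplies exactly the missing row, column and diagonal entry. This completes the induction. Take $W=W^{(0)}$.

For the signal, use the identity

$$xx^\top=\sum_{t<T}\big[a_tL_t(x)+a_t^2u_tu_t^\top\big]+P_Txx^\top P_T.$$

On the event (9), it gives

$$E=\frac{\lambda_1}{\sqrt n}\Big(\sum_{t<T}\big[(b_t-a_t)L_t(x)+(b_t^2-a_t^2)u_tu_t^\top\big]+P_T(rr^\top-xx^\top)P_T\Big)+O_P(1).$$

The terms in parentheses are mutually orthogonal. W.h.p., $|x|$, $|r|$ and all the $|a_t|$ and $b_t$ are at most $C\sqrt n$. Therefore

$$\|E\|_F^2\le C'\Big(\sum_{t<T}(a_t-b_t)^2+|P_Tm|^2\Big)+O_P(1).$$

Condition on $\mathcal F_{\gamma_t}$ for every coordinate. Then $u_t$ is fixed, and $x-m_t$ has independent centered entries of variance at most $R^2$. So $\mathbb E(a_t-b_t)^2\le R^2$. Also

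$$\mathbb E|P_Tm|^2\le\mathbb E|m-m_{T-1}|^2=n\big(\psi_R(\Gamma)-\psi_R(\gamma_{T-1})\big).$$

By (7), both contributions have expectation $O(\log n)$. ∎

### 6.6 Using the estimator

Put $\rho=\lambda/\lambda_1$. Run the estimator on $\rho Y_1+\sqrt{1-\rho^2}\,\xi$, with $\xi$ a fresh GOE matrix. Call the run *successful* if $\langle M,xx^\top\rangle\ge(q_*+\delta)n$.

With $E$ removed, the input has exactly the spiked Wigner law at strength $\lambda$. So with probability at least $\delta/2$, the conditional success probability given $(x,W)$ would be at least $\delta/2$.

For a suitable $C$, we have $\|E\|_F^2\le C\log n$ except with probability $\delta/4$. By Lemma 5, with probability at least $\delta/4$ the actual conditional success probability is at least $n^{-C'}$. Repeat the run $n^{C'+1}$ times with fresh $\xi$. With probability at least $\delta/4-o(1)$, some run succeeds.

By (5), w.h.p. $|m|^2\le(q_*+\delta/2)n$ and $|x+m|\le3\sqrt n$. Let $M$ come from a successful run, and let $e_j$ be its orthonormal eigenvectors. Since $\|M\|_F\le1$, Cauchy–Schwarz gives

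$$\frac{\delta n}2\le x^\top Mx-m^\top Mm=(x+m)^\top Mr\le|x+m|\,\max_j|\langle e_j,r\rangle|.$$

So some eigenvector $e$ has $|\langle e,r\rangle|\ge\delta\sqrt n/6$.

Let $f=\mathrm{diag}(\sqrt{V_i})\,e$. Then $|f|\le R$ and $\langle f,w\rangle=\langle e,r\rangle$. In (1), w.h.p. $|z|\le2\sqrt n$ and $\|A\|\le3\sqrt n$. By the choice of $\sigma$,

$$|\langle A^\top f,s\rangle|\ge\bar\sigma\frac{\delta\sqrt n}6-2\sigma R\sqrt n\ge\frac{\delta\sqrt n}{12},\qquad|A^\top f|\le3R\sqrt n.$$

Thus $A^\top f/|A^\top f|$ has absolute correlation at least $c_0=\delta/(36R)$ with $s$.

List these vectors for all runs and all eigenvectors. The list has polynomial size, and with probability at least $\delta/5$ it contains a vector of absolute correlation at least $c_0$.

Repeat on $O(1/\delta)$ disjoint batches of samples. Multiply each batch on the right by an independent Haar rotation, and undo the rotation on its candidates. The rotated batches are independent instances, so the combined list contains such a vector with probability at least $0.95$. For a given $d$, we do this for each of the $O(1)$ values of $n$ with $\lfloor\varepsilon n\rfloor=d$.

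### 6.7 Checking the candidates

Take $d$ fresh samples $(y_i,A_i)$. If a candidate $\hat s$ has $\langle\hat s,s\rangle=t$, then the pairs $(y_i,\langle A_i,\hat s\rangle)$ are i.i.d. from

$$\nu_t=\mathrm{Law}\Big(y,\ t\bar\sigma w+\sqrt{1-t^2\bar\sigma^2}\,g\Big),\qquad g\sim\mathcal N(0,1).$$

Under the null their law is $\nu_0$.

The map $t\mapsto\nu_t$ is continuous in total variation on $[-1,1]$. Also $\nu_t\neq\nu_0$ for $t\ne0$. Otherwise, comparing characteristic functions would show that $w$ given $y$ is Gaussian, whereas it is bounded. So the Kolmogorov distance between $\nu_t$ and $\nu_0$ has a positive minimum $4\eta'$ over $c_0\le|t|\le1$.

By the Vapnik–Chervonenkis inequality and a union bound, w.h.p. every candidate's empirical law is within $\eta'$ of its true law. Accept a candidate if its empirical law is at distance at least $2\eta'$ from $\nu_0$. Then, w.h.p.:

- under the null, no candidate is accepted;
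- under the alternative, every candidate with $|t|\ge c_0$ is accepted;
- every accepted candidate has $\nu_t$ at distance at least $\eta'$ from $\nu_0$, and hence $|t|\ge c$ for a constant $c>0$.

This gives both the test and the estimator, using $O(d)$ samples in total. ∎

## 7. Scope

Theorems 2 and 3 are unconditional. Theorem 1 rests on SI, which I do not derive from planted clique or from a worst-case assumption. The estimation theorem is proved for the Wigner model only. The transfer theorem uses rotational invariance of the noise, so it does not cover the non-Gaussian Wigner models of [PWBM].

## References

- [BBH] M. Brennan, G. Bresler, W. Huleihel. Reducibility and computational lower bounds for problems with planted sparse structure. COLT 2018.
- [BH] G. Bresler, A. Harbuzova. Computational equivalence of spiked covariance and spiked Wigner models via Gram–Schmidt perturbation. COLT 2025.
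- [BHJK] R.-D. Buhai, J.-T. Hsieh, A. Jain, P. Kothari. The quasi-polynomial low-degree conjecture is false. 2025.
- [BKW] A. Bandeira, D. Kunisky, A. Wein. Computational hardness of certifying bounds on constrained PCA problems. ITCS 2020.
- [Bol] E. Bolthausen. An iterative construction of solutions of the TAP equations for the Sherrington–Kirkpatrick model. Comm. Math. Phys., 2014.
- [BR] Q. Berthet, P. Rigollet. Complexity theoretic lower bounds for sparse principal component detection. COLT 2013.
- [CMW] M. Celentano, A. Montanari, Y. Wu. The estimation error of general first order methods. COLT 2020.
- [DKS] I. Diakonikolas, D. Kane, A. Stewart. Statistical query lower bounds for robust estimation of high-dimensional Gaussians and Gaussian mixtures. FOCS 2017.
- [DPLB] A. Damian, L. Pillaud-Vivien, J. Lee, J. Bruna. Computational-statistical gaps in Gaussian single-index models. COLT 2024.
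- [EKJ] A. El Alaoui, F. Krzakala, M. Jordan. Fundamental limits of detection in the spiked Wigner model. Ann. Statist., 2020.
- [FJSW] D. Fu, C. Jones, Y. Sohn, A. Wein. Degree-$o(n)$ optimality of approximate message passing. arXiv:2611.35830.
- [KWB] D. Kunisky, A. Wein, A. Bandeira. Notes on computational hardness of hypothesis testing: predictions using the low-degree likelihood ratio. 2019.
- [Li] Z. Li. Almost sharp equivalence between approximate message passing and low-degree polynomials. arXiv:2609.06988.
- [LKZ] T. Lesieur, F. Krzakala, L. Zdeborová. MMSE of probabilistic low-rank matrix estimation. Allerton 2015; and Constrained low-rank matrix estimation. J. Stat. Mech., 2017.
- [LM] M. Lelarge, L. Miolane. Fundamental limits of symmetric low-rank matrix estimation. Probab. Theory Related Fields, 2019.
- [MaW] C. Mao, A. Wein. Optimal spectral recovery of a planted vector in a subspace. arXiv:2105.15081.
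- [MV] A. Montanari, R. Venkataramanan. Estimation of low-rank matrices via approximate message passing. Ann. Statist., 2021.
- [MWe] A. Montanari, A. Wein. Equivalence of approximate message passing and low-degree polynomials in rank-one matrix estimation. 2022.
- [MWu] A. Montanari, Y. Wu. Statistically optimal first-order algorithms: a proof via orthogonalization. 2022.
- [NW] A. Nagda, A. Wein. From weak to strong testing in Gaussian models. arXiv:2609.36050.
- [PWBM] A. Perry, A. Wein, A. Bandeira, A. Moitra. Optimality and sub-optimality of PCA I: spiked random matrix models. Ann. Statist., 2018.
- [SW] Y. Sohn, A. Wein. Sharp phase transitions in estimation with low-degree polynomials. STOC 2025.
- [ZSWB] I. Zadik, M. J. Song, A. Wein, J. Bruna. Lattice-based methods surpass sum-of-squares in clustering. COLT 2022.
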